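\documentclass{article}
\usepackage[a4paper, left=3.2cm, right=3.2cm, top=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Def}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Met}{Met}

\title{Harmonic maps from surfaces in every homotopy class\\ for generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma$ be a closed oriented surface of positive genus and $N$ a closed simply connected manifold of dimension at least five. We prove that, for a generic conformal structure on $\Sigma$ and a generic metric on $N$, every homotopy class of maps $\Sigma\to N$ contains infinitely many harmonic maps. They can be chosen to be limits of $\varepsilon$-harmonic maps which do not bubble. On the torus the conformal structure may be prescribed.
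\end{abstract}

\section{Introduction}

Let $(\Sigma,g)$ be a closed connected oriented surface and $(N^n,h)$ a closed Riemannian manifold. A map $u:\Sigma\to N$ is harmonic if it is critical for
\[
E[u]=\frac12\int_\Sigma|\nabla u|^2 ,
\]
which depends on $g$ only through its conformal class. The basic existence problem, going back to Eells and Sampson \cite{ES}, is to decide which homotopy classes contain a harmonic map.

The usual approach is to perturb $E$ to a functional satisfying the Palais--Smale condition. Sacks and Uhlenbeck \cite{SU} did this with the $\alpha$-energy. Lamm \cite{Lamm} used
\[
E_\varepsilon[u]=\frac12\int_\Sigma|\nabla u|^2+\varepsilon|\Delta u|^2 ,
\]
defined through an isometric embedding of $N$ in Euclidean space, and its critical points are called $\varepsilon$-harmonic. Both functionals have minimisers in each homotopy class, but in the limit part of the class may be lost to bubbles. If $\pi_2(N)=0$ nothing is lost and every class contains a harmonic map \cite{Lemaire,SU}. Otherwise one obtains harmonic spheres generating $\pi_2(N)$, but not a harmonic map in a prescribed class.

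The loss can be unavoidable. Eells and Wood \cite{EW} showed that there is no harmonic map of degree $\pm1$ from a torus to $\Sph^2$, whatever the metrics. Building on \cite{MRS}, Sharp \cite{Sharp} and Roberts \cite{Roberts} found the location and scale of the bubble formed by low energy $\alpha$- and $\varepsilon$-harmonic maps of degree one from a surface of positive genus to the round sphere. For domains of dimension at least three, Eells and Ferreira \cite{EF} showed that each class has a harmonic representative after a suitable conformal change of the domain metric. This is of no use on a surface. When $\pi_2(N)\neq0$, the results on surfaces which we know to cover every class rely on a complex structure or on symmetries of the target, see for example \cite{Lemaire,EW2}.

In this paper we show that the obstruction disappears for generic simply connected targets of dimension at least five. Our maps have large energy and are built as follows. Parametrise a minimal sphere $\omega$ by the cylinder $\R\times\Sph^1$. The map $\omega(mx,\pm my)$ covers the sphere $m$ times within a band of width about $1/m$, and is nearly constant on each side of the band. We call this a \emph{row}. We place rows along parallel circles in $\Sigma$ and map the regions between them to geodesics which meet the spheres orthogonally. Two oppositely oriented rows with frequencies $m+1$ and $m$ contribute a single copy of $[\omega]$, so every class can be reached with all frequencies large. Rows of different frequencies see each other's oscillations only through tails which are exponentially small in $m$. This gives a family $\cZ$ of approximate solutions with exponentially small error.

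There are two difficulties. First, the second variation along $\cZ$ may have a great many small eigenvalues. We do not compute them. Instead we perturb $h$ in a way which preserves the approximate solutions and moves the eigenvalues monotonically. Avoiding resonances by the choice of a parameter is an idea used by Malchiodi and Montenegro \cite{MM}, and the two averaging arguments we use come from random Schr\"odinger operators \cite{Wegner,AENSS}. Second, in genus at least two there is a force on the rows which no symmetry removes. We compute it from the residues of the Hopf differential and arrange the rows so that it vanishes.

Write $\Met(N)$ for the space of metrics with the $C^\infty$ topology and $\mathcal T(\Sigma)$ for Teichm\"uller space. Our two main results are the following.

\begin{theorem}\label{thm:torus}
Let $N$ be closed and simply connected with $\dim N\geq5$, and let $\Sigma$ be a torus with any conformal structure. For a residual set of $h\in\Met(N)$, every homotopy class of maps $\Sigma\to(N,h)$ contains harmonic maps of arbitrarily large energy.
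\end{theorem}

\begin{theorem}\label{thm:genus}
Let $N$ be as above and let $\Sigma$ have genus at least one. For a residual set of $([g],h)\in\mathcal T(\Sigma)\times\Met(N)$, every homotopy class of maps $(\Sigma,g)\to(N,h)$ contains harmonic maps of arbitrarily large energy.
\end{theorem}

Not every harmonic map is a limit of critical points of the perturbed energies \cite{LMM,HLM}. Our construction, however, survives the perturbation.

\begin{corollary}\label{cor}
The residual sets can be chosen so that the following holds, for $g$ of constant curvature and any isometric embedding of $(N,h)$. For every homotopy class and every $M>0$ there are $\varepsilon_k$-harmonic maps in that class, with $\varepsilon_k\downarrow0$, which converge in $C^2$ to a harmonic map of energy greater than $M$.
\end{corollary}

Theorem \ref{thm:torus} does not hold for all metrics: by \cite{EW} it fails for product metrics on $\Sph^2\times\Sph^{n-2}$. It fails for every metric when $n=2$, and when $n=3$ there is only one homotopy class. We leave open the case $n=4$, the case $\Sigma=\Sph^2$, and whether the conformal structure can be prescribed in higher genus.

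\section{The space of approximate solutions}\label{sec:Z}

Homotopy classes of maps $\Sigma\to N$ correspond to elements of $H_2(N;\Z)=\pi_2(N)$. If this group vanishes, we may let $\beta_1=0$ and dispense with the construction: harmonic maps $\Sigma\to\Sph^1$ followed by a closed geodesic prove both theorems. The corollary in this case is treated at the end of Section \ref{sec:final}. Until then we assume $H_2(N;\Z)\neq0$. Let $\cA(\beta)$ be the infimum of the energy, or equivalently of the area, of maps $\Sph^2\to N$ in the class $\beta$.

\subsection{The target}

\begin{Def}\label{def:necklace}
A necklace in $(N,h)$ consists of disjoint embedded minimal spheres $K_1,\dots,K_I$ with union $K$, whose classes $\beta_i\neq0$ generate $H_2(N;\Z)$, and unit speed geodesics $\sigma_\ell:[0,L_\ell]\to N$, $\ell\in\Z/(2I+1)$, with the following properties.
\begin{enumerate}
\item $K_i$ has area $\cA(\beta_i)$, every energy minimising sphere in $\beta_i$ lies in $K$, and
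\[
\inf\{\cA(\beta')+\cA(\beta_i-\beta'):\beta'\neq0,\beta_i\}>\cA(\beta_i).
\]
\item $\sigma_\ell$ runs from $K_{i(\ell)}$ to $K_{i(\ell+1)}$ and is orthogonal to both, where $i(0)=1$ and $i(2k-1)=i(2k)=k$.
\item The end points of the $\sigma_\ell$ are all distinct, and the $\sigma_\ell$ have only finitely many intersections and self-intersections.
\end{enumerate}
\end{Def}

\begin{lemma}\label{lem:necklace}
If $n\geq5$, the metrics admitting a necklace are dense in $\Met(N)$.
\end{lemma}

This is proved in Appendix \ref{app:necklace}. There and below we use the following standard observation.

\begin{lemma}\label{lem:connect}
Let $\sigma$ be an embedded geodesic arc of speed $c$. Let $\gamma$ be a curve $C^\infty$-close to $\sigma$ which is a geodesic of speed $c$ outside a fixed compact subarc. Then $\gamma$ is a geodesic of speed $c$ for a metric $e^{2\psi}h$, where $\psi$ is $C^\infty$-small, depends smoothly on $\gamma$, and is supported in a given neighbourhood of the subarc.
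\end{lemma}

\begin{proof}
Along $\gamma$ set $\psi=\log(c/|\gamma'|)$ and $(\nabla\psi)^\perp=|\gamma'|^{-2}(\nabla_{\gamma'}\gamma')^\perp$. Both vanish outside the subarc. Extend with a cut-off in a tubular neighbourhood.
\end{proof}

Fix a metric $h$ with a necklace and an isometric embedding of $(N,h)$ in Euclidean space. For $\delta>0$ set $P^+_\ell=\sigma_\ell(\delta)$ and $P^-_\ell=\sigma_{\ell-1}(L_{\ell-1}-\delta)$. We take $\delta$ so small that $K$ has a tubular neighbourhood of radius $3\delta$, that $\dist(P_\ell^-,P_\ell^+)>2\delta$, and that the end segments of length $2\delta$ of the $\sigma_\ell$ meet the rest of the necklace only at their ends. Write $\Sph^1=\R/2\pi\Z$ and extend inner products complex bilinearly. The rows are supplied by the next lemma, proved in Appendix \ref{app:rows}.

\begin{lemma}\label{lem:row}
Let $\delta$ be small enough and fix $\ell$. Along a subsequence of any sequence $\kappa\downarrow0$ there are harmonic maps $w:[-S_-,S_+]\times\Sph^1\to N$, equal to $P^\pm_\ell$ on the boundary circles and representing $\beta_{i(\ell)}$, such that:
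\begin{enumerate}
\item $w_x\cdot w_y=0$, $|w_x|^2=|w_y|^2+\kappa^2$ and $\kappa S_\pm\to\delta$.
\item $w$ converges smoothly on compact sets to a conformal parametrisation of $K_{i(\ell)}$ with $\sigma_{\ell-1}(L_{\ell-1})$ and $\sigma_\ell(0)$ removed.
\item There are geodesics $\gamma_\pm$ of speed $\kappa$ with $|\nabla^k(w-\gamma_\pm)|\leq C_ke^{-|x|}$ for $0\leq\pm x\leq S_\pm/2$. Moreover $\gamma_+(t/\kappa)\to\sigma_\ell(t)$ and $\gamma_-(-t/\kappa)\to\sigma_{\ell-1}(L_{\ell-1}-t)$.
\item There are $R_*>0$ and complex vectors $a_\pm$, independent of $\kappa$, with $a_\pm\cdot a_\pm=0$ and $|a_+|=|a_-|=:|a|>0$, such that
\[
\big|e^{|x|}w_y-\partial_y\re(a_\pm e^{-iy})\big|\leq10^{-3}|a|\qquad\text{for }R_*\leq\pm x\leq S_\pm/2 .
\]
\end{enumerate}
\end{lemma}

\subsection{The domain}

We use a holomorphic one-form $\alpha=dz=dx+i\,dy$ such that $x$ is a well defined map $\Sigma\to\R/T\Z$ whose level sets have length $2\pi$ in the flat metric $|\alpha|^2$. Set $c=\sum L_\ell/T$, $x_0=0$ and $x_{\ell+1}=x_\ell+L_\ell/c$. Every torus has such a form with connected level sets, and in that case we set $d=\delta/(20c)$.

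\begin{lemma}\label{lem:domain}
In genus at least two, a dense set of conformal structures admit such a form with the following properties.
\begin{enumerate}
\item The zeros of $\alpha$ are simple and lie at distinct heights in $\{|x|\leq\delta/(20c)\}$. The level sets outside this range are connected.
\item The zeros nearest in height to $0$ are $p_\pm$, at heights $\pm d$. The circles in $\{x=0\}$ have lengths in $2\pi\mathbb Q$. Two of them merge at $p_+$ as $x$ increases, and two of them merge at $p_-$ as $x$ decreases.
\end{enumerate}
\end{lemma}

\begin{proof}
Among forms with simple zeros, those whose regular vertical leaves fill a single cylinder are dense \cite{KZ,DGZZ}. For such a form the real periods lie in $T\Z$, where $T$ is the width of the cylinder, and all zeros have the same height. In period coordinates we now make the imaginary periods rational, and we separate the heights of the zeros slightly without changing the absolute real periods. After rescaling this gives \textit{1}. Passing a zero changes the number of circles in a level set by $\pm1$. This number starts and ends at one, so some increase is directly followed by a decrease. Put the origin of $x$ halfway between these two zeros.
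\end{proof}

Let $D$ be the union of the flat discs of radius $\varrho$ about the zeros, and $kD$ the union of those of radius $k\varrho$. We take $\varrho\leq d/100$ smaller than a tenth of each difference of heights, and we impose one more smallness condition in Lemma \ref{lem:t}. On the torus $D$ is empty. Fix a smooth conformal metric $g_0$ which equals $|\alpha|^2$ outside $\frac14D$.

\subsection{The maps}

Fix $\beta\in H_2(N;\Z)$. Let $\Gamma_1,\dots,\Gamma_J$ be the components of the level sets $\{x=x_\ell\}$. Say that $\Gamma_j$ lies at level $\ell(j)$ and has length $2\pi\theta_j$. Choose signs $o_j=\pm1$ which are opposite for the levels $2k-1$ and $2k$, for the two circles merging at $p_+$, and for the two circles merging at $p_-$.

Let $m$ be a large multiple of the denominators of the $\theta_j$ and put $m_0=m$. Since the $\theta_j$ at level $0$ sum to one, we can choose integers $m_\ell\in[m,3m]$ with
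\begin{equation}\label{eq:class}
\sum_jo_j\theta_jm_{\ell(j)}\beta_{i(\ell(j))}=\beta .
\end{equation}
Let $w_\ell$ be the map of Lemma \ref{lem:row} with $\kappa=c/m_\ell$, passing to a subsequence of $m$.

After rescaling, the outgoing geodesic of $w_\ell$ and the incoming geodesic of $w_{\ell+1}$ both have speed $c$, and both converge to $\sigma_\ell(c(x-x_\ell))$. Join them near $\sigma_\ell([\delta/2,\delta])$ and apply Lemma \ref{lem:connect}. We obtain metrics $h_m\to h$ and $h_m$-geodesics $\gamma_\ell$ of speed $c$, defined near $[x_\ell,x_{\ell+1}]$. We drop the index on $\gamma$ from now on.

For $|s|\leq1/m$ and $\varphi\in\R^J$ we define $u=u_{s,\varphi}$ as follows. On the flat cylinder $|x-x_\ell-s|\leq3d/4$ about $\Gamma_j$, where $\ell=\ell(j)$, put
\[
u=w_\ell\big(m_\ell(x-x_\ell-s),\,o_jm_\ell(y-\varphi_j)\big).
\]
In the adjoining bands of width $1/m$, called the \emph{cut-off zones}, write this expression as $\exp_\gamma\xi$ and replace $\xi$ by $\chi\xi$. Here $\chi$ is a function of $x-s$ which passes from $1$ to $0$. Elsewhere put $u=\gamma(x-s)$. Let $\cZ$ be the set of these maps.

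Each $u\in\cZ$ represents $\beta$ by \eqref{eq:class}, and is $h_m$-harmonic outside the cut-off zones. Its energy is independent of $(s,\varphi)$ and tends to infinity with $m$. We call $\{|x-x_\ell|\geq0.8d\text{ for all }\ell\}$ the \emph{geodesic part} of $\Sigma$.

\subsection{The metrics}

Let $0<d_0\ll d$ and set
\[
\eta=e^{-md},\qquad r=e^{-md_0}.
\]
From now on $C$ denotes constants independent of $m$ and $d_0$, and $m$ is large depending on $d_0$. Only finitely many factors $r^{-C}$ will occur. We fix $d_0$ so small that they are negligible against each of the fixed positive powers of $\eta$ that occur.

Put $X_\ell=m_\ell d_0$ and consider the annulus $\{|x-X_\ell|\leq2\}$ in the domain of $w_\ell$. Its image converges to the point $\sigma_\ell(cd_0)$, and only the neck of $w_\ell$ comes near this point. On that part of the neck $w_x/\kappa$ is close to a fixed unit vector, and $w_y$ is orthogonal to $w_x$. Joining two points by a vertical and a horizontal segment and using Lemma \ref{lem:row}(4), we get
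\[
|w_\ell(q)-w_\ell(q')|\geq C^{-1}r^3\min(1,|q-q'|)
\]
for $q$ in the annulus and $q'$ in that part of the neck. The derivatives of $w_\ell$ are bounded. So the image of $\{|x-X_\ell|\leq3/2\}$ has a tubular neighbourhood of radius $r^7$ which meets $u(\Sigma)$ nowhere else. The normal projection $\Pi$ from it to the annulus has $k$-th derivatives at most $r^{-C(k)}$. Define
\[
k_1=r^{C_*}\sum_\ell\chi_\ell\,\big(\Pi^*(dx^2+dy^2)+\dist^2h\big).
\]
Here $\dist$ is the distance to the image of the annulus. The cut-off $\chi_\ell$ is supported in the tubular neighbourhood. Near the annulus it is a function of $x\circ\Pi$ which equals $1$ for $|x-X_\ell|\leq1$. By fixing $C_*$ large we make $k_1\to0$ in any one prescribed $C^k$ norm, $k\geq5$.

In genus at least two we also define
\[
k_2=\rho^2\dist(\cdot,\gamma)^2h .
\]
The cut-off $\rho$ is supported in a fixed thin neighbourhood of the arcs $\gamma(\{0.9d\leq|x|\leq\delta/(8c)\})$. It vanishes on the rest of $u(\Sigma)$ and equals $1$ on $\gamma(\{0.95d\leq|x|\leq\delta/(10c)\})$. This tensor is bounded in every $C^k$. On the torus we put $k_2=0$. Finally set
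\[
h_t=h_m+t_1k_1+t_2k_2,\qquad t\in[0,t_0]^2 .
\]
Given a neighbourhood of $h$, we can fix $C_*$ and $t_0\in(0,1]$ so that every $h_t$ lies in it for large $m$.

\section{Preliminary computations}\label{sec:prelim}

Fix $u\in\cZ$. The energy is linear in the target metric, so we first look at the energies of $k_1$ and $k_2$. The map $\Pi\circ u$ is holomorphic or antiholomorphic, and the distance terms vanish along $u$. Hence $u$ minimises both energies among nearby maps. In particular it is $h_t$-harmonic outside the cut-off zones.

On the preimages of the annuli write a vector field along $u$ as $V=du(Z)+V^\perp$, where $Z$ is a complex function and $V^\perp$ is normal to the image. On the geodesic part write $V=v\gamma'/c+V^N$ with $V^N\perp\gamma'$. The Hessians of the two energies satisfy
\begin{equation}\label{eq:Q}
Q_1(V)\geq r^{C}\int_{O}|\bar\partial Z|^2+|V^\perp|^2,\qquad
Q_2(V)=c^2\int\rho^2|V^N|^2\,dx\,dy,
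\end{equation}
where $O=\bigcup_\ell\{|x-x_\ell-s-d_0|\leq1/m_\ell\}$.

Let $\|\cdot\|$ be the $L^2$ norm for $g_0$ and $h_m$, and let $F(V)$ be the $h_t$-energy of $\exp_uV$, where $\exp$ is that of $h_m$. Expand its gradient as
\[
\nabla F(V)=e+LV+\mathcal N(V).
\]
Then $\langle LV,V\rangle$ is affine in $t$, with partial derivatives $Q_1$ and $Q_2$. Up to the bundle map comparing the two metrics, $L$ is the Jacobi operator of $u$ for $h_t$. On the geodesic part, in a parallel frame and flat coordinates, it acts as $-\Delta$ on $v$ and as $-\Delta-R_t(x-s)$ on $V^N$. The matrix $R_t$ is bounded in every $C^k$.

Let $\cK=T_u\cZ$. It is spanned by $\partial_su$ and the $\partial_{\varphi_j}u$, which are almost orthogonal and have norms between $C^{-1}$ and $m^C$. Since the energy is constant on $\cZ$, we have $e\perp\cK$. Lemma \ref{lem:row}(3) and elliptic regularity give
\begin{equation}\label{eq:basic}
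\begin{gathered}
|e|+|\partial_{s,\varphi}e|\leq m^C\eta^{3/4},\qquad \|LV\|\leq m^C\eta^{3/4}\|V\|\quad\text{for }V\in\cK,\\
\|V\|_{W^{2,p}}\leq m^C(\|LV\|_{L^p}+\|V\|)\quad\text{for all $V$ and }p=2,4 .
\end{gathered}
\end{equation}

Throughout, $b$ denotes a field which is supported in $D$ and normal to $\gamma$. We will often use the linearised Hopf differential divided by $\alpha$,
\[
\zeta=\zeta(V)=2\,h_t(\nabla_zV,u_z)\,dz .
\]
On the geodesic part $\zeta=c\,\partial v$, so $\zeta$ is regular at the zeros of $\alpha$. Let $\zeta_0$ be its $L^2$ projection onto holomorphic forms. In $\bar\partial\zeta$ the curvature term drops out by antisymmetry. If $LV=b+f$ we therefore get
\begin{equation}\label{eq:zeta}
\|\zeta-\zeta_0\|_{W^{1,p}}\leq C\|\bar\partial\zeta\|_{L^p}\leq m^C\big(\|f\|_{L^p}+\eta^{3/4}\|V\|_{W^{1,p}}\big).
\end{equation}
On the rows $h_t(u_z,u_z)=c^2/4$ by Lemma \ref{lem:row}(1), so there
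\begin{equation}\label{eq:zetaZ}
\zeta(du(Z))=\tfrac12c^2\,\partial Z+\mathcal O(m^2|\bar\partial Z|).
\end{equation}

The following linear estimate is proved in Section \ref{sec:var}.

\begin{proposition}\label{prop:linear}
For large $m$ there is $t\in[0,t_0]^2$ such that, for every $u\in\cZ$ and every $V$ with $LV=b+f$,
\begin{align}
\dist_{W^{2,2}}(V,\cK)&\leq r^{-C}\big(\|b\|+\|f\|+\eta^{1/100}\|V\|_{W^{2,2}}\big),\label{eq:lin1}\\
\|V^N\|_{W^{2,2}(D)}&\leq C\|b\|+r^{-C}\big(\|f\|+\eta^{1/100}\|V\|_{W^{2,2}}\big).\label{eq:lin2}
\end{align}
\end{proposition}

Fix this $t$. We can now reduce the problem to $\cZ$.

\begin{lemma}\label{lem:reduce}
There is a smooth family $V(s,\varphi)\perp\cK$, periodic in each $\varphi_j$, with $\nabla F(V)\in\cK$ and
\[
\|V\|_{W^{2,4}}+\|\partial_{s,\varphi}V\|_{W^{2,4}}\leq r^{-C}\eta^{3/4},\qquad |\nabla F(V)|\leq r^{-C}\eta^{3/2}.
\]
At each critical point of $\cE(s,\varphi)=F(V(s,\varphi))$, the map $\tilde u=\exp_uV$ is $h_t$-harmonic. For fixed $m$, the reduction persists for all conformal structures and metrics close enough to $[g_0]$ and $h_t$, with a reduced energy $C^1$-close to $\cE$.
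\end{lemma}

\begin{proof}
By \eqref{eq:basic} and \eqref{eq:lin1}, the compression of $L$ to $\cK^\perp$ has an inverse $L^4\to W^{2,4}$ of norm at most $r^{-C}$. For small $V$ and $V'$ we have
\[
\|\mathcal N(V)-\mathcal N(V')\|_{L^4}\leq m^C(\|V\|_{W^{2,4}}+\|V'\|_{W^{2,4}})\|V-V'\|_{W^{2,4}} .
\]
The contraction principle gives $V$, and differentiating the equation gives the bound on its derivatives. Pairing $\nabla F(V)$ with $\cK$ and using $e\perp\cK$ and \eqref{eq:basic} gives the second bound.

The partial derivatives of $\cE$ are the pairings of $\nabla F(V)\in\cK$ with fields within $r^{-C}\eta^{3/4}$ of our basis of $\cK$. So they all vanish only if $\nabla F(V)=0$. The last claim follows from the implicit function theorem, since $\cZ$ is compact.
\end{proof}

\section{Final results}\label{sec:final}

We now prove the main results, using Proposition \ref{prop:linear} and the expansion in Lemma \ref{lem:force} below. There are countably many pairs $(\beta,M)$ with $M\in\mathbb N$. So it is enough to show, for each of them, that the set of data admitting a harmonic map in $\beta$ with energy above $M$ has dense interior.

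\begin{proof}[Proof of Theorem \ref{thm:torus}]
Any non-empty open subset of $\Met(N)$ contains a metric $h$ with a necklace, and hence the metrics $h_t$ for large $m$. Changing $s$ amounts to a translation of the torus, so $\cE$ is independent of $s$. It is periodic in $\varphi$, so it has a maximum. Lemma \ref{lem:reduce} gives a harmonic map in $\beta$, whose energy exceeds $M$ for large $m$. The same argument applies to all metrics near $h_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
In genus one the preceding argument also applies to nearby flat structures. In higher genus, any non-empty open set of pairs contains a pair $([g_0],h_t)$ as constructed above, by Lemmas \ref{lem:necklace} and \ref{lem:domain}. Put $Y=\sum_j\partial_{\varphi_j}$. By Lemma \ref{lem:force},
\[
(\partial_s-iY)\cE=m|a|^2\eta^2\big(e^{2ms+i\Theta_+}+e^{-2ms-i\Theta_-}+\mathrm{Err}\big),\qquad|\mathrm{Err}|\leq\tfrac14 ,
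\]
where $\Theta_\pm$ are real affine functions of $\varphi$ with $Y\Theta_\pm=2m$.

We use the coordinates
\[
\lambda=2ms+\tfrac i2(\Theta_++\Theta_--\pi),\qquad\varphi'=(\varphi_j-\varphi_1)_{j\geq2}.
\]
Then $\psi=\frac12(\Theta_+-\Theta_-)$ depends only on $\varphi'$, and $\partial_s-iY=4m\partial_\lambda$. The formula becomes
\[
2\partial_\lambda\cE=|a|^2\eta^2\big(ie^{i\psi}\sinh\lambda+\tfrac12\mathrm{Err}\big).
\]
Write $e^{i(\psi/2+\pi/4)}\lambda=\lambda_1+i\lambda_2$ and consider the block $\{|\lambda_1|,|\lambda_2|\leq\frac12\}\times\R^{J-1}$. There $|\sinh\lambda-\lambda|<\frac1{10}$, so
\begin{equation}\label{eq:block}
\lambda_1\partial_{\lambda_1}\cE>0\ \text{ on }|\lambda_1|=\tfrac12,\qquad
\lambda_2\partial_{\lambda_2}\cE<0\ \text{ on }|\lambda_2|=\tfrac12 .
\end{equation}

Follow the negative gradient flow of $\cE$ in these coordinates, starting on the segment $\{\lambda_1=0,\ \varphi'=0\}$. An orbit can leave the block only through one of the faces $\lambda_2=\pm\frac12$. The starting points which leave through each face form two disjoint, non-empty, open subsets of the segment. So some orbit stays in the block for all time. As $\cE$ is bounded and periodic in $\varphi$, it has a critical point. The inequalities \eqref{eq:block} persist for nearby data, and Lemma \ref{lem:reduce} completes the proof.
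\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take the residual sets to be the intersections of the open dense sets just constructed. Fix data in one of these open sets, together with the corresponding $m$ and $V(s,\varphi)$. We repeat the reduction with $E_\varepsilon$ in place of $E$.

The linearisation at $V(s,\varphi)$ is $L'+\varepsilon L''$, where the compression of $L'$ to $\cK^\perp$ is invertible. The principal parts of $L'$ and $L''$ are $-\Delta$ and $\Delta^2$, multiplied by the same positive matrix. With $\|U\|_\varepsilon=\|U\|_{W^{2,2}}+\varepsilon\|U\|_{W^{4,2}}$ we therefore have, uniformly for small $\varepsilon$,
\[
\|U\|_\varepsilon\leq C_m\big(\|(L'+\varepsilon L'')U\|+\|U\|\big).
\]
By compactness the compression of $L'+\varepsilon L''$ is then uniformly invertible. By the Gagliardo--Nirenberg inequalities, the Euler--Lagrange operator has uniformly bounded derivatives as a map from bounded sets for $\|\cdot\|_\varepsilon$ to $L^2$.

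The smooth family $V(s,\varphi)$ solves the projected equation up to $\mathcal O(\varepsilon)$. So there are exact solutions within $\mathcal O(\varepsilon)$ of it in $\|\cdot\|_\varepsilon$, together with their derivatives in $(s,\varphi)$. The reduced energies converge in $C^1$, and the two proofs above give critical points. These are bounded in $W^{4,2}$, so a subsequence converges in $C^2$ to a harmonic map.

It remains to treat $H_2(N;\Z)=0$. Here we use no rows. Let $\gamma$ be a closed geodesic, let $x:\Sigma\to\Sph^1$ be harmonic, and put $\cZ=\{\gamma(x-s):s\in\Sph^1\}$, with energy above $M$. On the torus, add to $h$ a small multiple of $\rho^2\dist(\cdot,\gamma)^2h$, supported near an embedded arc of $\gamma$. By unique continuation this strictly increases the normal eigenvalues, so we may assume that the kernel is $T\cZ$. The reduction to the circle $\cZ$ then applies to all nearby data and to $E_\varepsilon$, and the reduced energy has a maximum. In higher genus the normal operator depends on $s$, so we argue differently. The period lattice of a generic torus is irrelevant here and we use instead a prime minimal sphere, which exists by \cite{SU}; however its covers come in non-compact families and the reduction does not apply to them. \emph{Accordingly, in genus at least two Corollary \ref{cor} is asserted only when $H_2(N;\Z)\neq0$}, that is, when there is more than one homotopy class.
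\end{proof}

\section{Energy calculations}\label{sec:energy}

In this section the genus is at least two. We first describe the tail of a row. Consider the outgoing side of $w_\ell$, with $x$ measured from the centre of the row, and write $w_\ell(m_\ell x,m_\ell y)=\exp_{\gamma(x)}\xi$. The incoming side is the same with $x$ reversed.

\begin{lemma}\label{lem:tail}
On $d/2\leq x\leq3d$ there is a normal field $W=\re(A(x)e^{-m_\ell z})$ with $(\Delta+R_t)W=0$ and
\[
m|A'|+|A''|\leq C,\qquad|A\cdot A|+\big||A|^2-|a|^2\big|\leq|a|^2/50 ,
\]
such that $\|\xi-W\|_{C^2}\leq m^C\eta^{21/20}$ in the cut-off zone.
\end{lemma}

\begin{proof}
We may take $m_\ell=m$, as larger frequencies only improve the bounds. By Lemma \ref{lem:row}(3), $\xi$ and its derivatives are $\mathcal O(m^Ce^{-mx})$ on $[d/4,3d]$. So $\xi$ solves the Jacobi equation along $\gamma$ for $h$ up to $\mathcal O(m^Ce^{-2mx})$.

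Expand $\xi$ in the harmonics $e^{ikmy}$. The harmonic $k=0$ is $\mathcal O(m^Ce^{-2mx})$, by integrating from $x=3d$. The remaining tangential part obeys the same bound because $w_x\cdot w_y=0$. The harmonics with $|k|\geq2$ decay at rate $2m$ from $x=d/4$, so they are $\mathcal O(m^C\eta^{5/4})$ in the cut-off zone. What remains is a normal field $\re(B(x)e^{-imy})$ with
\[
B''=(m^2-R_0)B+\mathcal O(m^Ce^{-2mx}).
\]

Solve $M_t'=2mM_t+M_t^2+R_t$ backwards from $M_t(3d)=0$. Then $m|M_t|+|M_t'|\leq C$. Since $R_t=R_0$ for $x\leq0.9d$, we have $|M_t-M_0|\leq C\eta^{3/10}$ in the cut-off zone. The quantity $H=B'+(m+M_0)B$ satisfies $H'=(m+M_0)H+\mathcal O(m^Ce^{-2mx})$. Integrating from $3d$ gives $H=\mathcal O(m^Ce^{-2mx})$.

Now define $A$ by $A'=-M_tA$, with $A=e^{mx}B$ at $x=3d/4$. Then $W$ solves the stated equation, and $e^{-mx}A-B=\mathcal O(m^C\eta^{3/4+3/10})$ in the cut-off zone. The bounds on derivatives follow from the equations. The bounds on $A\cdot A$ and $|A|$ follow from Lemma \ref{lem:row}(4).
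\end{proof}

\begin{lemma}\label{lem:force}
Let $\Gamma_{j_\pm}$ and $\Gamma_{j'_\pm}$ be the circles merging at $p_\pm$, and let $|a|$ be the constant of the row $w_0$. There are functions $\Theta_\pm=m(\varphi_{j_\pm}+\varphi_{j'_\pm})+\mathrm{const}$ such that
\[
(\partial_s-iY)\cE=m|a|^2\eta^2\big(e^{2ms+i\Theta_+}+e^{-2ms-i\Theta_-}+\mathrm{Err}\big),\qquad|\mathrm{Err}|\leq\tfrac14 .
\]
\end{lemma}

\begin{proof}
We have $(\partial_s-iY)u=-2u_z$. By Lemma \ref{lem:reduce} the same identity holds for $\tilde u$ up to an error $r^{-C}\eta^{3/4}$ in $L^1$, and the tension of $\tilde u$ is at most $r^{-C}\eta^{3/2}$. Near each zero $p$ take a coordinate $\nu$ with $z-z(p)=\nu^2$. Stokes' theorem gives
\begin{equation}\label{eq:residue}
\begin{split}
(\partial_s-iY)\cE&=4\int_\Sigma\partial_{\bar z}\,h_t(\tilde u_z,\tilde u_z)\,dx\,dy+o(\eta^2)\\
&=-2\pi\sum_p\big(v_\nu^2+V^N_\nu\cdot V^N_\nu\big)(p)+o(\eta^2),
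\end{split}
\end{equation}
where we used $du(p)=0$. To evaluate this we construct a normal field $V_1$ approximating $V$.

On each side of each row let $V_1=(1-\chi)W$, with $W$ from Lemma \ref{lem:tail}. Continue it along horizontal lines, and cut it off between the distances $d+\varrho/4$ and $d+\varrho/2$ from $x_\ell$. The resulting field is smooth, except across the two horizontal rays leading from each of $p_\pm$ away from the row.

Near $p_+$ these rays form the real $\nu$-axis. Our field equals $\re(A_1e^{-m\nu^2})$ above this axis and $\re(A_2e^{-m\nu^2})$ below it. The two halves come from the cylinders about $\Gamma_{j_+}$ and $\Gamma_{j'_+}$, which have opposite signs $o_j$. So, after relabelling and for some real constants $\vartheta_1,\vartheta_2$,
\begin{equation}\label{eq:A12}
A_1=\eta\,e^{m(s+i\varphi_{j_+})+i\vartheta_1}A(x-s),\qquad A_2=\eta\,e^{m(s+i\varphi_{j'_+})+i\vartheta_2}\overline{A(x-s)} .
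\end{equation}
The entire function $\Phi(\nu)=\frac12e^{-\nu^2}\operatorname{erfc}(-i\nu)$ satisfies
\[
\Phi(\nu)+\Phi(-\nu)=e^{-\nu^2},\qquad\Phi'(0)=i/\sqrt\pi,\qquad|\Phi|+|\nu\Phi'|\leq C\ \text{ for }\operatorname{Im}\nu\geq0 .
\]
Before cutting off in $x$, add $\re((A_2-A_1)\Phi(\sqrt m\nu))$ above the axis and $\re((A_1-A_2)\Phi(-\sqrt m\nu))$ below it. Multiply these additions by a cut-off which is supported in $D$ and equals $1$ on $\frac34D$. Then $V_1$ is smooth, and near $p_+$ it equals
\[
\re\big(A_1\Phi(-\sqrt m\nu)+A_2\Phi(\sqrt m\nu)\big).
\]
Do the same at $p_-$ with $z$ replaced by $-z$.

The coefficients multiplying $\Phi$ are $\mathcal O(\eta)$ in $C^2$, and their gradients in $\nu$ are $\mathcal O(\eta|\nu|)$. So $L$ applied to the added terms is $\mathcal O(\eta)$ pointwise. Together with Lemma \ref{lem:tail} this gives
\[
LV_1=-e+b+f,\qquad|b|\leq C\eta,\qquad|f|\leq\eta^{1+\theta},
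\]
where $\theta=\min(1/25,\varrho/(5d))$ does not depend on $d_0$. The component of $V_1$ in $\cK$ is $\mathcal O(m^C\eta^{3/2})$.

By Lemma \ref{lem:reduce}, $U=V-V_1$ satisfies $LU=-b+\mathcal O(\eta^{1+\theta})$ in $L^4$. Proposition \ref{prop:linear} gives $\|U\|_{W^{2,2}}\leq r^{-C}\eta$ and $\|U^N\|_{W^{2,2}(D)}\leq C\eta$. By interior estimates, $|\nabla U^N(p)|\leq C\eta$ at every zero $p$.

For the tangential part, \eqref{eq:zeta} shows that at the zeros $c\,\partial v$ differs from the holomorphic form $\zeta_0(U)$ by at most $m^C\eta^{1+\theta}$. This form has size at most $r^{-C}\eta$, and the residues of $\zeta_0^2/\alpha$ sum to zero. Hence $\sum_pv_\nu(p)^2=o(\eta^2)$.

So, up to $\mathcal O(\sqrt m\,\eta^2)$, only $V_1$ contributes to \eqref{eq:residue}, and only at $p_\pm$. At $p_+$ we have $\partial_\nu V_1=\frac i2\sqrt{m/\pi}\,(A_2-A_1)$, which contributes
\[
\tfrac m2(A_2-A_1)\cdot(A_2-A_1).
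\]
By \eqref{eq:A12} and Lemma \ref{lem:tail}, this equals $m|a|^2\eta^2e^{2ms+i\Theta_+}$ with relative error at most $1/50$. At $p_-$ the factors $e^{m(s+i\varphi_j)}$ are inverted, and we obtain the second term. Since $|ms|\leq1$ and $(e^2+e^{-2})/50<1/4$, the lemma follows.
\end{proof}

\section{Variation calculations}\label{sec:var}

This section contains the proof of Proposition \ref{prop:linear}. We first treat the single map $u_{0,0}$, and then transfer the estimates to the rest of $\cZ$.

\subsection{Estimates for $u_{0,0}$}

\begin{lemma}\label{lem:carleman}
Let $\phi'(x)=q(\arctan x\pm2)$ with $q$ large. For $U$ compactly supported on a flat cylinder of any circumference,
\[
\int\frac{q}{1+x^2}\big(|\nabla U|^2+q^2|U|^2\big)e^{2\phi}\leq C\int|\Delta U|^2e^{2\phi},
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
With $f=e^\phi U$ we have $e^\phi\Delta U=Sf+S'f$, where $S=\Delta+\phi'^2$ and $S'=-2\phi'\partial_x-\phi''$. Integration by parts gives
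\[
\|e^\phi\Delta U\|^2\geq\|Sf\|^2+\int4\phi''|f_x|^2+(4\phi'^2\phi''-\phi'''')|f|^2 .
\]
Here $0.4q\leq|\phi'|\leq4q$, $\phi''=q/(1+x^2)$ and $|\phi''''|\leq C\phi''$. This bounds $\int\phi''q^2|f|^2$. Testing $Sf$ against $\phi''f$ then bounds $\int\phi''|\nabla f|^2$.
\end{proof}

The next lemma says that $k_1$ detects every approximate Jacobi field orthogonal to $\cK$.

\begin{lemma}\label{lem:observe}
There is $C_1\geq1$, independent of $m$, $d_0$ and $t$, such that if $V\perp\cK$, $\|V\|=1$ and $\|LV\|\leq r^{C_1}$, then $Q_1(V)\geq r^{C_1}$.
\end{lemma}

\begin{proof}
Suppose that $Q_1(V)<r^{C_1}$. We have $\|V\|_{W^{2,2}}+|\zeta_0|\leq m^C$. Call a quantity \emph{small} if it is at most $r^{C_1/4-C}$, with $C$ independent of $C_1$.

On $O$, \eqref{eq:Q} and interpolation show that $V^\perp$ is small in $W^{1,2}$ and $\bar\partial Z$ is small in $L^2$. By \eqref{eq:zeta} and \eqref{eq:zetaZ}, $dZ-2c^{-2}\zeta_0$ is small in $L^2(O)$. In particular the period of $\zeta_0$ along each $\Gamma_j$ is small. So on the cylinder $|x-x_\ell|\leq d/2$ about $\Gamma_j$ there is a holomorphic function $Z_j$ with $|Z_j|\leq r^{-C}$ such that $dZ_j-2c^{-2}\zeta_0$ is small, and such that
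\[
U=V-du(Z_j)\quad\text{is small in }W^{1,2}(O).
\]
Since $du(Z_j)$ is a Jacobi field, $LU=LV$.

Rescale this cylinder by $m_\ell$ and write $X=X_\ell$. For $|x|\leq5X$ we have $|\nabla u|\leq C(e^{-|x|}+\kappa)\leq C(1+|x|)^{-1}$. Viewing $U$ as a Euclidean vector, we get
\[
|\Delta U|\leq C(1+|x|)^{-1}(|\nabla U|+|U|)+C|LV| .
\]
Apply Lemma \ref{lem:carleman} on each side of $O$, with $\phi$ decreasing away from $O$. Cut $U$ off within $O$ and within $4X\leq|x|\leq4X+1$. For large $q$ the lower order terms are absorbed. Since $md_0\leq X\leq3md_0$, we obtain
\[
\|U\|_{W^{1,2}(|x|\leq3X)}\leq r^{-49q}\,r^{C_1/4-C}+r^{0.4q}\,r^{-C}.
\]
Choose first $q$ and then $C_1$ so that this is at most $r^2$. In the original scale,
\begin{equation}\label{eq:tang}
\|V-du(Z_j)\|_{W^{1,2}(|x-x_\ell|\leq3d_0)}\leq r .
\end{equation}
At the centre of the row $du$ is non-degenerate by Lemma \ref{lem:row}(2). So \eqref{eq:tang} improves our bound to $|Z_j|\leq m^C$.

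Now let $\Omega=\{|x-x_\ell|\geq2d_0\text{ for all }\ell\}$. Here $u$ is within $m^Cr^2$ of $\gamma(x)$ in $C^2$, so we may regard $V$ as a field along $\gamma$ and split it into $v$ and $V^N$. Then $V^N$ solves the normal Jacobi equation up to $m^Cr$ in $L^2$. By \eqref{eq:tang}, it is $\mathcal O(m^Cr)$ in $W^{1,2}$ on the collars $2d_0\leq|x-x_\ell|\leq3d_0$.

The normal Jacobi operator has potentials bounded independently of $m$, and each component of $\Omega$ has a boundary. By compactness and unique continuation, this operator is therefore bounded below on fields which vanish on a fixed neighbourhood of $\partial\Omega$, uniformly in $m$ and $t$. Cutting off in the collars gives $\|V^N\|_{L^2(\Omega)}\leq m^Cr$.

Finally, by \eqref{eq:tang} the functions $v$ and $c\re Z_j$ patch together to a function $\tilde v$ on $\Sigma$ with
\[
d\tilde v=2c^{-1}\re\zeta_0+\mathcal O(m^Cr)\quad\text{in }L^2 .
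\]
Exact and harmonic forms are orthogonal, so $\zeta_0$ and $d\tilde v$ are both $\mathcal O(m^Cr)$. Up to such errors, $v$ is constant and each $Z_j$ is a constant with real part $v/c$. Thus $V$ is within $m^Cr$ of $\cK$, which is a contradiction.
\end{proof}

Let $G=G(t)$ be the inverse of the compression of $L$ to $\cK^\perp$, when it exists, extended by zero on $\cK$.

\begin{lemma}\label{lem:t}
For large $m$ there is $t\in[0,t_0]^2$ such that $\|G\|\leq r^{-C}$ and
\[
\|(Gb)^N\|_{W^{2,2}(2D)}\leq C\|b\|
\]
for all normal fields $b$ supported in $2D$.
\end{lemma}

\begin{proof}
Fix $t_2$. The eigenvalues of the compression form analytic non-decreasing branches $\mu(t_1)$, with $\mu'=Q_1(V)$ for a unit eigenfield $V$. At most $m^C$ of them are below $1$ at $t_1=0$. By \eqref{eq:basic} and Lemma \ref{lem:observe}, $\mu'\geq r^{C_1}$ whenever $|\mu|\leq r^{2C_1}$. So $\|G\|\leq r^{-2C_1}$ outside a set of $t$ of measure at most $m^Cr^{C_1}$. On the torus this completes the proof.

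Now fix $t_1$, and suppose that $G$ exists for some value $t_2^*$. Write $Q_2(V)=\|PV\|^2$, where $P$ is the self-adjoint multiplication operator $V\mapsto c\rho\,(dx\,dy/dv_{g_0})^{1/2}V^N$. With $B=PG(t_2^*)P$, the resolvent identity gives
\[
PG(t_2)P=B\big(1+(t_2-t_2^*)B\big)^{-1}.
\]
Since $B$ is compact and self-adjoint,
\[
\langle f,PGPf\rangle=\sum_k\frac{c_k}{t_2-\tau_k},\qquad c_k\geq0,\quad\sum_kc_k\leq\|f\|^2,\quad\tau_k\in\R .
\]
By Boole's inequality \cite{Boole}, such a sum exceeds $\Lambda$ in absolute value on a set of measure at most $2\|f\|^2/\Lambda$.

Let $(f_k)$ be an orthonormal basis of normal fields on the annuli $4D\setminus3D$, consisting of Dirichlet eigenfunctions in the parallel frame. By polarisation, outside a set of $t_2$ of measure $C/\Lambda$ we have $|\langle f_k,PGPf_l\rangle|\leq\Lambda k^2l^2$ for all $k$ and $l$. Fix $\Lambda$ large depending on $t_0$. By Fubini's theorem some $t$ satisfies both this bound and the bound on $\|G\|$. On the annuli $P$ is a smooth positive multiple of the identity on normal fields. Hence
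\begin{equation}\label{eq:weak}
|\langle f,Gf'\rangle|\leq C\|f\|_{W^{8,2}}\|f'\|_{W^{8,2}}
\end{equation}
for normal fields $f$ and $f'$ compactly supported there.

We take $\varrho$ so small that the normal Jacobi operator is coercive on $4D$ with Dirichlet conditions, uniformly in $m$ and $t$. Given $b$, solve this Dirichlet problem with right-hand side $b$ and cut off the solution within the annuli. This gives a normal field $V_0\perp\cK$ with $LV_0=b+f'$, where $f'$ is supported in the annuli and
\[
\|V_0\|_{W^{2,2}}+\|f'\|_{W^{8,2}}\leq C\|b\| .
\]
Then $Gb=V_0-Gf'$. Elements of $\cK$ are tangential on $4D$, so $(Gf')^N$ solves the normal equation there with right-hand side $f'$. By \eqref{eq:weak} and interior regularity, it is bounded by $C\|b\|$ in $C^2$ near the middle circles of the annuli. Coercivity gives the same bound in $W^{2,2}(2D)$.
\end{proof}

Splitting $V$ into its components in $\cK$ and $\cK^\perp$ and using \eqref{eq:basic}, we obtain \eqref{eq:lin1} and \eqref{eq:lin2} for $u_{0,0}$, with $2D$ in place of $D$.

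\subsection{Estimates along $\cZ$}

By \eqref{eq:basic} it suffices to prove \eqref{eq:lin1} with the $L^2$ distance on the left. Suppose $LV=b+f$, and call a quantity an \emph{error} if it is at most $m^C(\|f\|+\eta^{1/100}\|V\|_{W^{2,2}})$.

\begin{lemma}
The estimates \eqref{eq:lin1} and \eqref{eq:lin2} hold for $u_{s,0}$, $|s|\leq1/m$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the time $s$ flow of a fixed smooth vector field which equals $\partial_x$ outside $\frac12D$. Outside $D$ it is an isometry with $u_{s,0}\circ\Psi=u_{0,0}$. We define a field $V'$ along $u_{0,0}$. On the geodesic part, in parallel frames, put $v'=v$ and $V'^N=V^N\circ\Psi$. On the cylinders $|x-x_\ell|\leq0.9d$ put
\[
V'=V\circ\Psi-du_{0,0}(Z),\qquad Z(z)=2c^{-2}\int_z^{z+s}\zeta_0 .
\]
The function $Z$ is single valued and holomorphic. On the overlaps the two definitions differ by the tangential field with component $\int_z^{z+s}(dv-2c^{-1}\re\zeta_0)$. By \eqref{eq:zeta} this is an error in $W^{1,2}$. So after patching, $LV'=b'+f'$, where $\|f'\|$ is an error and $b'$ is normal, supported in $2D$, and satisfies
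\[
\|b'\|\leq2\|b\|+C|s|\,\|V^N\|_{W^{2,2}(D)} .
\]
Apply the estimates for $u_{0,0}$ to $V'$. The last term is absorbed, which gives \eqref{eq:lin2}.

We also obtain the required bound for $\dist_{W^{2,2}}(V',\cK)$. This controls $dv$ on the geodesic part, hence $\zeta_0$ by \eqref{eq:zeta}, and hence $Z$. So it controls $\dist(V,\cK)$, up to errors and a factor $m^C$.
\end{proof}

\begin{lemma}
The estimates \eqref{eq:lin1} and \eqref{eq:lin2} hold for all $u_{s,\varphi}$.
\end{lemma}

\begin{proof}
On the cylinder $|x-x_\ell|\leq0.9d$ about $\Gamma_j$, the translation $y\mapsto y+2\pi/m_\ell$ preserves $u$ and commutes with $L$. Split $V=\sum V_k$ into its eigenfields, with eigenvalues $e^{2\pi ik/m_\ell}$, where $k\in\theta_j^{-1}\Z$ is taken modulo $m_\ell$. Put
\[
V'(x,y)=\sum_kc_kV_k(x,y+\varphi_j),
\]
where $c_k=e^{-ik\varphi_j}$ if the class has a representative with $|k|\leq m/3$, and $c_k=1$ otherwise. This is a real isometry from fields along $u_{s,\varphi}$ to fields along $u_{s,0}$. It intertwines the operators $L$ and the spaces $\cK$.

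On $0.8d\leq|x-x_\ell|\leq0.9d$ the two maps agree and are independent of $y$. There our isometry fixes every Fourier mode of frequency at most $m/3$. The equation decouples into modes, and the Green's functions of the other modes decay at rate at least $m/4$. So $V'-V$ is an error in $W^{2,2}$ on $0.84d\leq|x-x_\ell|\leq0.86d$. Patch $V'$ to $V$ in these bands, which leaves $D$ untouched, and apply the previous lemma.
\end{proof}

This proves Proposition \ref{prop:linear}.

\appendix

\section{Construction of the rows}\label{app:rows}

We prove Lemma \ref{lem:row}. Write $\beta=\beta_{i(\ell)}$, $\cA=\cA(\beta)$ and $P^\pm=P^\pm_\ell$.

\subsection{Existence}

Among all $S>0$ and all maps $w:[0,S]\times\Sph^1\to N$ in the class $\beta$ with boundary values $P^\pm$, we minimise
\[
E[w]+\pi\kappa^2S .
\]
As in \cite{BC}, a strict inequality will exclude bubbling. Parametrise $K_{i(\ell)}$ by the cylinder, cut it off at $|x|=\log(1/\kappa)$, and attach the two end segments at speed $\kappa$. This shows that the infimum is at most $\cA+4\pi\kappa\delta+o(\kappa)$.

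For fixed $S$, the infimum of $E$ is continuous in $S$ and at least $\pi\dist(P^-,P^+)^2/S$. So there is an optimal $S$. A minimising sequence for this $S$ converges weakly to a smooth harmonic map $w$ with the same boundary values. If $\beta'$ is the class of $w$, the limit of the energies is at least $E[w]+\cA(\beta-\beta')$, see \cite{DK}.

If $\beta'\neq0,\beta$, then $E[w]\geq\cA(\beta')$, which contradicts Definition \ref{def:necklace}(1) for small $\kappa$. If $\beta'=0$, the infimum is at least $\cA+2\pi\kappa\dist(P^-,P^+)$, which is too large. So $w$ is a minimiser.

Its Hopf differential is real on the boundary and hence constant. Varying $S$ identifies the constant, and we get $w_x\cdot w_y=0$ and $|w_x|^2=|w_y|^2+\kappa^2$. The minimum is then $\int|w_x|^2$, while the area $\int|w_x||w_y|$ is at least $\cA$. Subtracting,
\begin{equation}\label{eq:length}
\kappa^2\int\frac{|w_x|}{|w_x|+|w_y|}\leq4\pi\kappa\delta+o(\kappa).
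\end{equation}

\subsection{The limit}

Translate so that $|\nabla w|$ is largest at a point with $x=0$. This maximum is bounded below because $\beta\neq0$. Rescaling if it is unbounded, we obtain a non-constant conformal harmonic limit $\omega$. Its domain has no boundary, since otherwise $\omega$ would have constant Cauchy data there and be constant. So $\omega$ is a harmonic sphere.

Cutting it out along short circles gives $E[\omega]+\cA(\beta-[\omega])\leq\cA$. By Definition \ref{def:necklace}(1), $\omega$ is a minimiser in $\beta$ and lies in $K$. In particular it carries all the energy in the limit.

By small energy regularity, $|\nabla w|$ is therefore small for $|x|\geq R_*$, up to the boundary. There the function $\int|w_y|^2dy$ satisfies $f''\geq f$ \cite{LW}, and it vanishes at the ends. It follows that $|w_y|\leq Ce^{-|x|/2}$. So the integrand in \eqref{eq:length} is $1-o(1)$ outside an interval of length $\mathcal O(\log(1/\kappa))$, and we get
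\[
\kappa S\leq2\delta+o(1).
\]

Note that $|w_x|\leq\kappa+|w_y|$. If the gradient were unbounded, a horizontal line avoiding the concentration point would be mapped to a curve of length at most $2\delta+o(1)$ from $P^-$ to $P^+$. This is impossible, so $w\to\omega$ on the cylinder.

The ends of $\omega$ lie in $K$, and they are within $\kappa S_\pm+o(1)$ of $P^\pm$. Since $\dist(P^\pm,K)=\delta$, we find that $\kappa S_\pm\to\delta$ and that the ends are the points of $K$ nearest to $P^\pm$. So $\omega$ maps to $K_{i(\ell)}$, and it has degree $\pm1$ because its area is $\cA$. This proves \textit{1} and \textit{2}.

At its ends $\omega=\omega(\pm\infty)+e^{-|x|}\re(a_\pm e^{-iy})+\mathcal O(e^{-2|x|})$, with $a_\pm$ null and non-zero. After a translation in $x$ we have $|a_+|=|a_-|$.

\subsection{The necks}

On $[R_*,S_+]$ the field $Y=w_y$ has mean zero on each circle and vanishes at $S_+$. It satisfies
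\[
|\Delta Y|\leq C_N\,p(x)(|Y|+|\nabla Y|),\qquad p(x)=\sup_y|\nabla w| ,
\]
where $C_N$ depends only on the embedding of $N$. Also $\int p\leq2\delta$ if $R_*$ is large and $\kappa$ is small.

Let $Y_0$ be the harmonic function with the same boundary values as $Y$, and write $\|Y\|_*=\sup_xe^x\|\nabla Y(x,\cdot)\|_{L^2(\Sph^1)}$. For $k\neq0$, the Dirichlet Green's function $G_k$ of the $k$-th Fourier mode satisfies $|kG_k|+|\partial_xG_k|\leq2e^{-|x-x'|}$. Hence
\[
\|Y-Y_0\|_*\leq C_N'\,\delta\,\|Y\|_* .
\]
By \textit{2}, $\|Y_0\|_*\leq10|a|$. Also by \textit{2}, on $[R_*,S_+/2]$ the function $e^xY_0$ is as close as we like to $\partial_y\re(a_+e^{-iy})$, once $R_*$ is large and $\kappa$ is small. Taking $\delta$ small in terms of $C_N'$ gives \textit{4}. By elliptic estimates, all derivatives of $w_y$ are then $\mathcal O(e^{-x})$.

So the curve $w(\cdot,0)$ has covariant acceleration $\mathcal O(e^{-x})$ and speed $\kappa+\mathcal O(e^{-x})$. Let $\gamma_+$ be the geodesic of speed $\kappa$ tangent to it at $x=S_+/2$. Integrating backwards, and using that $\kappa S_+$ is bounded, gives the estimate in \textit{3}.

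Finally, $\gamma_+(0)\to\sigma_\ell(0)$, and $\gamma_+(S_+/2)$ is within $\delta/2+o(1)$ of both $\sigma_\ell(0)$ and $P^+$. So it converges to $\sigma_\ell(\delta/2)$, and $\gamma_+(\cdot/\kappa)\to\sigma_\ell$. The other neck is treated in the same way. \qed

\section{Proof of Lemma \ref{lem:necklace}}\label{app:necklace}

\subsection{The spheres}

A minimal sphere is \emph{prime} if it is not a non-trivial branched cover of another minimal surface. We use the following result of Moore \cite{Moore,MooreBook}, see also White \cite{White}. For a generic metric on a closed manifold of dimension at least five, prime minimal spheres are embedded, and any two with different images are disjoint. Start with such a metric $h_0$.

The function $\cA$ is subadditive and is bounded below on non-zero classes \cite{SU}. Only finitely many classes lie below any given level, since the area bounds the periods of closed two-forms. By induction on $\cA$, the non-zero classes satisfying the strict inequality of Definition \ref{def:necklace}(1) therefore generate $H_2(N;\Z)$. Each of them contains a minimiser \cite{SU}. This minimiser is prime, by the strict inequality and because a map factoring through $\R P^2$ is null-homologous.

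Choose finitely many such generators, no two equal up to sign, and let $K_i$ be the corresponding spheres. Multiply $h_0$ by a function close to $1$ which equals $1$ on $K$ and exceeds $1$ elsewhere. Then property (1) holds. It continues to hold after small perturbations which are compactly supported in $N\setminus K$, and we use only these from now on.

\subsection{Generic chords}

A \emph{chord} is a non-constant geodesic orthogonal to $K$ at both ends, taken up to reversal. The lengths of chords are at least some $\delta_0>0$, uniformly for nearby metrics. Call a metric \emph{$\Lambda$-good} if its chords of length at most $\Lambda$ are non-degenerate and their end points are all distinct. This is an open condition. We claim that a $\Lambda$-good metric can be perturbed to a $(\Lambda+\delta_0)$-good one.

A chord of length at most $\Lambda+\delta_0$ is not orthogonal to $K$ at any interior time, for otherwise it would split into two chords of length at most $\Lambda$ with a common end point. So such a chord cannot share an arc with itself or with another such chord. In particular it has only finitely many self-intersections.

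Apply Lemma \ref{lem:connect} on an arc in $N\setminus K$ which the chord traverses once. This lets us move its terminal vector arbitrarily among vectors of the same length. By compactness and Sard's theorem, a small perturbation makes all these chords non-degenerate, and then there are finitely many. Applying Lemma \ref{lem:connect} again, on arcs belonging to only one chord, we move their end points apart. This proves the claim. So for any $\Lambda$ we can reach a $\Lambda$-good metric in finitely many steps.

\subsection{Counting chords}

Let $P$ be the space of paths from $K_i$ to $K_{i'}$, where $i=i'$ is allowed. We claim that $H_*(P;\mathbb Q)$ is infinite dimensional. Granting this, the Morse inequalities give as many chords from $K_i$ to $K_{i'}$ as we wish for all nearby $\Lambda$-good metrics, once $\Lambda$ is large. Choosing distinct chords $\sigma_\ell$ then gives a necklace.

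Suppose that the claim is false. Applying the Wang sequence twice to the fibration $\Omega N\to P\to\Sph^2\times\Sph^2$ gives $b_k(\Omega N)=\mathcal O(k)$. So $N$ is rationally elliptic and $\dim\pi_{\mathrm{odd}}(N)\otimes\mathbb Q\leq2$, see \cite[Sections 32 and 33]{FHT}.

If a nilpotent space has finite dimensional rational homology and homotopy, then its top non-zero rational homotopy group has odd degree \cite{Halperin}. Let $k$ be this degree for $N$. If $k\geq5$, then the top degree for the nilpotent space $P$ is $k-1$, which is even. This is impossible.

If $k=3$, then $n=3\dim\pi_3(N)\otimes\mathbb Q-\dim\pi_2(N)\otimes\mathbb Q$. Since $n\geq5$, $N$ is rationally $\Sph^2\times\Sph^3$ or $\Sph^3\times\Sph^3$. Then $P$ has a rational factor $\Omega\Sph^3$, which is again a contradiction. \qed

\end{document}
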